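# Time Scales of Condensation in the Zero-Range Process

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zero-range process with hop rates $u(n)\simeq 1+b/n$ in the thermodynamic limit at supercritical density. For every $b>2$ we prove that, from any initial configuration, a single condensate forms within a time of order $\tau\ln^2L$. Here $L$ is the number of sites, and $\tau$ is $L^3$, $L^2\ln L$ or $L^2$ in one, two or more dimensions. For symmetric hopping, $\tau$ is the exact order of the slowest relaxation other than the motion of the condensate. We then obtain the $L$ eigenvalues which describe that motion, including their prefactors. This result holds for every $b>2$, in every dimension, and for symmetric or driven hopping, except that the driven ring requires $b>3$. In the thermodynamic limit, the motion had previously been derived only for the symmetric ring with $b>20$.

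## 1. Introduction

An exactly known steady state tells us which phases a many-particle system can exhibit. It does not tell us how quickly a phase is reached, or how long a broken symmetry survives on a finite lattice. The zero-range process (ZRP) [1] is a natural model in which to ask these questions. Its steady state factorises. For hop rates $u(n)\simeq1+b/n$ with $b>2$, all the mass above a critical density collects on one site [2–5].

The dynamics is less well understood. The review of Evans and Hanney [2] presents mean-field and random walk arguments [4, 6] for the coarsening time. For symmetric hopping these give $L^3$, $L^2\ln L$ and $L^2$ in dimensions $d=1$, $2$ and $d>2$. Godrèche and Luck [7] argued that the condensate then relocates after a time of order $L^b$, or $L^{b+1}$ on the symmetric ring.

Most rigorous work keeps the lattice fixed and sends the particle number to infinity. In that limit both relocation [8–10] and coarsening [11, 12] are understood, as is relocation with two species [13]. Bounds for growing lattices at diverging density are given in [14]. At fixed density, the closest result is that of Armendáriz, Grosskinsky and Loulakis [15]. They proved that on the symmetric ring with $b>20$ an existing condensate performs a Lévy flight.

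Here we work at fixed density, down to the condensation threshold $b>2$. We also treat higher dimensions, driven hopping and arbitrary initial conditions.

Several of our tools are borrowed:

- The comparison with independent birth–death chains is from [15].
- The combination of a drift estimate with a local Poincaré inequality follows the general method of [16].
- The two-cluster test function and the harmonic coordinates are adapted from [8, 10, 11].
- The use of a resolvent follows [17].

The main new ingredients are a Poincaré inequality valid on the whole configuration space and a test function which accommodates several clusters at once.

Section 2 defines the model and states the results. Section 3 treats coarsening and section 4 the motion of the condensate. Section 5 lists what remains open.

## 2. Definition and main results

### 2.1 Definition and steady state

The lattice has $L$ sites and holds $N$ particles, $\eta_x$ of them at site $x$. A particle hops from $x$ to $y$ with rate $u(\eta_x)W(y-x)$. We consider two geometries.

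- A periodic hypercubic lattice in $d$ dimensions. Here $W$ is a fixed nearest-neighbour probability distribution which uses every axis. We call the case $d=1$, $W(1)\ne W(-1)$ the *driven ring*.
- The fully-connected lattice, with sites in $\mathbb Z/L\mathbb Z$ and $W(y)=1/(L-1)$ for $y\neq0$.

We assume that $u(0)=0$, that $u(n)>0$ for $n\geq1$, and that
$$u(n)=1+b/n+O(n^{-2}),\qquad b>2 .$$
The critical single-site distribution $\nu(n)\propto\prod_{i\le n}u(i)^{-1}$ satisfies
$$\nu(n)u(n)=\nu(n-1),\qquad \nu(n)=An^{-b}\,(1+O(1/n)).\tag{1}$$
Its mean is the critical density $\rho_c$. We take $N/L\to\rho>\rho_c$ and write $\Delta=N-\rho_cL$ for the excess mass.

The steady state is $P(\eta)=Z^{-1}\prod_x\nu(\eta_x)$. We write $\langle\cdot\rangle$ for its average and $\|\cdot\|$ for its $L^2$ norm. The symbol $E$ denotes an average over independent sites with law $\nu$. A semicolon restricts an average to an event.

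Throughout, $L$ is large. The symbols $\lesssim$ and $\asymp$ hide constants independent of $L$. In $O(L^{-a})$ the exponent $a>0$ may decrease from line to line, and so absorbs logarithms.

Let $e_x$ denote one particle at $x$. The generator is
$$\mathcal Lg(\eta)=\sum_{x,y}u(\eta_x)W(y-x)\,[g(\eta-e_x+e_y)-g(\eta)].$$
Its adjoint $\mathcal L^\dagger$ generates the ZRP with $W$ reflected. For a configuration $\xi$ of $N-1$ particles put $g_\xi(x)=g(\xi+e_x)$ and $P'(\xi)=Z^{-1}\prod_x\nu(\xi_x)$. By (1), $P'(\xi)\asymp P(\xi+e_x)$ for every $x$, and the Dirichlet form is
$$D(g):=-\mathrm{Re}\langle g^*\mathcal Lg\rangle=\sum_\xi P'(\xi)\,\mathcal E(g_\xi),\qquad \mathcal E(h)=\tfrac12\sum_{x,y}W(y-x)|h(y)-h(x)|^2 .\tag{2}$$

Let $M=\max_x\eta_x$. The condensate position $X$ is chosen uniformly among the sites holding $M$ particles, and $\pi_x(\eta)$ is the probability that $X=x$. For each of the $L$ lattice wave vectors $k$ we set
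$$\psi_k=\sum_x\pi_x\,e^{ik\cdot x}.$$
The steady state conditioned on $X=x$ is $P_x=L\pi_xP$.

### 2.2 The single-particle walk

Let $c(y)$ be the probability that a walk with steps $W$, started at $0$, reaches $y\ne 0$ before returning to $0$. Let $R(y)$ be the effective resistance, that is, the least constant for which $|h(y)-h(0)|^2\le R(y)\mathcal E(h)$. We put $R=\max_yR(y)$ and $\mathcal C=\sum_{y\ne0}c(y)$.

For a set $B$ of sites and $z\in B$, let $h_z^B(w)$ be the probability that the walk from $w$ first enters $B$ at $z$. Write $Wh(w)=\sum_yW(y)h(w+y)$. The function $(W-1)h^B_z$ vanishes off $B$, sums to zero, and is non-negative except at $z$. Its value at $z$ is $-\mathcal E(h^B_z)$, so $\mathcal E(h^B_z)$ is the probability of escaping from $z$ to $B\setminus z$. Hence
$$c(y)=c(-y)\ge \frac1{R(y)},\qquad \mathcal E(h_z^B)\le c_B:=\sum_{w\ne w'\in B}c(w-w').\tag{3}$$
For symmetric $W$ one has $c(y)=1/R(y)$.

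It is standard [18] that $R(y)\asymp|y|$ for $d=1$, $R(y)\asymp\ln(2+|y|)$ for $d=2$, and $R(y)\asymp1$ for $d\ge3$ and on the fully-connected lattice. On the driven ring $c(y)\ge|W(1)-W(-1)|$. Since $c\le1$, it follows that
$$\Omega:=\max\Big\{\max_yc(y)R(y),\ \frac{R\,\mathcal C}{L}\Big\}\lesssim\begin{cases}L&\text{on the driven ring,}\\ \ln L&\text{otherwise.}\end{cases}\tag{4}$$

### 2.3 Main results

The first time scale is
$$\tau=L^2R\asymp\begin{cases}L^3&d=1,\\ L^2\ln L&d=2,\\ L^2&d\ge3\text{ or fully connected.}\end{cases}$$

**Theorem A (coarsening).** *Let $b>2$ and $\rho>\rho_c$. On each lattice of section 2.1 there is a constant $C$ such that the following hold.*

*(i) For every function $g$ there are numbers $\mu_x$ with*
$$\sum_x\langle\pi_x|g-\mu_x|^2\rangle\le C\tau D(g).\tag{5}$$

*(ii) Start from any configuration. Consider an event which is invariant under lattice translations and depends only on the trajectory after time $C\tau\ln^2L$. Its probability differs from its steady state value by at most $C(\ln L)^{-1/2}$.*

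*(iii) If $W$ is symmetric, the $(L+1)$th smallest eigenvalue of $-\mathcal L$ is of exact order $1/\tau$.*

In particular, at any given time after $C\tau\ln^2L$ there is a single condensate with probability tending to one.

To describe its motion we define
$$\kappa=\frac{A}{I_b\,\Delta^{b+1}},\qquad I_b=\int_0^1t^b(1-t)^b\,dt,\qquad \omega_k=\kappa\sum_{y\ne0}c(y)(1-\cos k\cdot y).\tag{6}$$
The $\omega_k$ are the relaxation rates of a walker which jumps by $y$ with rate $\kappa c(y)$.

**Theorem B (motion of the condensate).** *Let $b>2$ and $\rho>\rho_c$, with $b>3$ on the driven ring. For every $k$, $-\mathcal L$ has an eigenvalue $\lambda_k$ with eigenfunction $v_k$ such that, uniformly in $k$,*
$$\lambda_k=\omega_k\,(1+O(L^{-a})),\qquad\|v_k-\psi_k\|=O(L^{-a}).\tag{7}$$
*All other eigenvalues have real part $\gtrsim1/\tau$. In the steady state, for fixed $n$,*
$$\Big\langle\prod_{j=1}^ne^{ik_j\cdot[X(t_j)-X(t_{j-1})]}\Big\rangle=\prod_{j=1}^ne^{-\omega_{k_j}(t_j-t_{j-1})}+O(L^{-a}),\tag{8}$$
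*uniformly in the $k_j$ and in the times $t_0<\dots<t_n$.*

By Theorem A(ii), equation (8) also holds from any initial configuration, with error $O((\ln L)^{-1/2})$, provided $t_0\ge C\tau\ln^2L$.

The total jump rate of the walker is $q=\kappa\mathcal C$. Under the hypotheses of Theorem B,
$$q\gtrsim L^{-b-1},\qquad q\tau\lesssim L^{2-b}\Omega=O(L^{-a}),\qquad \frac q{\ln L}\lesssim\omega_k\le2q\quad(k\neq0).\tag{9}$$
The last lower bound follows from $\omega_k\ge\kappa L\min_yc(y)$ and section 2.2.

### 2.4 Explicitly solvable cases

For $u(n)=1+b/n$ one has $A=(b-1)\Gamma(b)$, so
$$\tau_0:=\frac1{\kappa L}=\frac{b\,\Gamma(b+1)}{(b-1)\Gamma(2b+2)}\,\frac{\Delta^{b+1}}L .$$
This is the time obtained in [7] from a Markovian ansatz. Theorem B relates it to the true relaxation times, for $k\ne0$.

**a) Fully-connected lattice.** Here $c(y)=L/[2(L-1)]$, so $1/\lambda_k\sim2\tau_0$. This confirms the factor 2 estimated from simulations in [7].

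**b) Totally asymmetric ring ($b>3$).** Here $c(y)=1$, so $1/\lambda_k\sim\tau_0$. The limiting ratio is therefore 1, rather than the value 1.26 extrapolated in [7].

**c) Symmetric ring.** Here $c(y)=L/[2y(L-y)]$. For $k=2\pi j/L$ with $j$ fixed,
$$L\tau_0\,\lambda_k\to\int_0^1\frac{1-\cos2\pi jv}{2v(1-v)}\,dv .$$
By (8), the increments of $X(L\tau_0t)/L$ converge to those of a Lévy flight. Up to a factor 2 in the normalisation of time, this is the process of [15], now obtained for all $b>2$. Our convergence is that of finite-dimensional distributions. The convergence in [15] is that of paths, after deleting the time spent outside the single-condensate configurations.

## 3. Coarsening

In this section we prove parts (i) and (ii) of Theorem A. It suffices to take $g$ real. We put
$$|\nabla g|(\xi)=\max_{x,y}|g_\xi(x)-g_\xi(y)|,$$
and let $D_x(g)$ be the sum of $P'(\xi)|\nabla g|^2(\xi)$ over those $\xi$ which have a strict maximum at $x$. We shall repeatedly use
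$$\sum_xD_x(g)\le\sum_\xi P'(\xi)|\nabla g|^2(\xi)\le RD(g),\qquad \sum_y(1+\xi_y)^2\lesssim L\max_y\xi_y .\tag{10}$$

For a large constant $M_0$, define the basin $V_x$ and its core $U_x$ by
$$V_x=\{\eta_x>M_0,\ \eta_y<\eta_x\ \forall y\ne x\},\qquad U_x=\{\eta_x\ge7\Delta/8,\ \eta_y\le\Delta/8\ \forall y\ne x\}.$$

### 3.1 Transport of mass to the largest cluster

We first show that a basin has no deep traps outside its core. For every $\vartheta>0$ there are $M_0$ and $C_\vartheta$ such that, for $\beta=0$ and $\beta=1$,
$$\langle M^{-2\beta}g^2;V_x\setminus U_x\rangle\le\vartheta\,\langle M^{-2\beta}g^2;V_x\rangle+C_\vartheta L^{2-2\beta}D_x(g).\tag{11}$$

To prove this, fix $y\neq x$ and freeze all sites other than $x$ and $y$. Then $s=\eta_x+\eta_y$ is fixed. Given $\eta_y\le\eta_x$, the variable $j=\eta_y$ has law $p_s(j)\propto\nu(j)\nu(s-j)$ on $0\le j\le s/2$. By (1), $p_s(j)\asymp\nu(j)$ uniformly in $s$.

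Let $\alpha$ be non-decreasing with $0\le\alpha(j)\le j$, and let $\bar\alpha_s$ be its mean under $p_s$. Since $b>2$,
$$0\le\sum_{i\ge j}p_s(i)(\alpha(i)-\bar\alpha_s)\lesssim j^2p_s(j).$$
Write $\eta^y=\eta-e_y+e_x$. For any $H\ge0$ supported on $V_x$, summation by parts gives
$$\langle(\alpha(\eta_y)-\bar\alpha_s)H\rangle\lesssim\big\langle\eta_y^2\,(H(\eta)-H(\eta^y))_+\big\rangle.\tag{12}$$
Only $\eta\in V_x$ contributes on the right, and then $\eta^y\in V_x$ too.

We abbreviate
$$[F]=\langle M^{-2\beta}F;V_x\rangle,\qquad \partial_yg=g(\eta^y)-g(\eta),\qquad Y=\Big[\sum_{y\ne x}\eta_y^2\,|g|\,|\partial_yg|\Big],$$
and note that $g(\eta)^2-g(\eta^y)^2\le2|g||\partial_yg|$. We now apply (12) twice. The implied constants do not depend on $M_0$ or on the threshold $K_0$ introduced next.

First take $\alpha(j)=j\mathbf 1_{j>K_0}$ and $H=s^{-2\beta}g^2\mathbf 1_{V_x}$. Here $\bar\alpha_s\lesssim K_0^{2-b}$ and $M\le s\le2M$. Summing over $y$, with $T=\sum_{y\ne x}\eta_y\mathbf 1_{\eta_y>K_0}$, we obtain
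$$[Tg^2]\lesssim K_0^{2-b}L\,[g^2]+Y.\tag{13}$$

Next take $\alpha(j)=j$ and $H=M^{-2\beta}\chi(M/\Delta)g^2\mathbf 1_{V_x}$. The cut-off $\chi$ equals 1 up to $7/8$ and falls linearly to 0 at $15/16$. By dominated convergence, $\bar\alpha_s\to\rho_c$ as $s\to\infty$. So, for large $M_0$, we have $\sum_{y\ne x}(\eta_y-\bar\alpha_s)\ge\Delta/32$ on the support of $H$. The factor $M^{-2\beta}\chi(M/\Delta)$ changes by $O(M^{-2\beta-1})$ when $M$ increases by one. Hence
$$L\,[g^2\mathbf 1_{M\le7\Delta/8}]\lesssim\Big[\frac{g^2}M\sum_{y\ne x}\eta_y^2\Big]+Y\le\frac{K_0N}{M_0}[g^2]+[Tg^2]+Y.\tag{14}$$

On $V_x\setminus U_x$ either $M<7\Delta/8$ or $T>\Delta/8$. By (13) and (14), the left side of (11) is therefore at most a constant times
$$(K_0^{2-b}+K_0/M_0)[g^2]+Y/L .$$
To bound $Y$ we use $|g||\partial_yg|\le\vartheta'g^2/M+M(\partial_yg)^2/\vartheta'$. In the second term we change variable to $\xi=\eta-e_y$, which still has its strict maximum $M$ at $x$. Then (10) gives
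$$Y/L\lesssim\vartheta'[g^2]+L^{2-2\beta}D_x(g)/\vartheta' .$$
Choosing $\vartheta'$ small, $K_0$ large and then $M_0$ large proves (11).

### 3.2 Ties and small maxima

Configurations outside the basins are controlled by the following inequality. For any numbers $\mu_x$ and $\beta=0,1$,
$$\sum_x\langle\pi_xM^{-2\beta}(g-\mu_x)^2\rangle\lesssim\sum_x\langle M^{-2\beta}(g-\mu_x)^2;V_x\rangle+RD(g),\tag{15}$$
where the constant depends on $M_0$.

Sample $(\eta,x)$ with probability $P(\eta)\pi_x(\eta)$. If $\eta\notin V_x$, then $\eta_x\le N/2$. In that case choose a particle uniformly among those not at $x$, and move it to $x$.

The probability of sampling $(\eta,x)$ and moving a particle from $y$ is $\lesssim P'(\xi)\pi_x(\eta)(1+\xi_y)/N$, where $\xi=\eta-e_y$. Since $\sum_y(1+\xi_y)\lesssim N$, the move ends at a given $\eta'$ with probability $\lesssim P(\eta')$. For the same reason, the mean square change of $g$ is $\lesssim RD(g)$.

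The new configuration has $\pi_x(\eta')=1$, so both bounds persist when the move is repeated. After at most $M_0+1$ moves we are in $V_x$, and $M$ has changed by a bounded factor. The triangle inequality now gives (15).

### 3.3 The Poincaré inequality

We use the discrete Hardy criteria of [19]. For positive weights $w_j$ one has $\mathrm{Var}_\nu F\lesssim\sum_jw_j(F(j+1)-F(j))^2$, provided
$$\nu[n,\infty)\sum_{j<n}w_j^{-1}$$
is bounded in $n$. The same inequality holds for $\mathrm{Ent}\,F^2=E[F^2\ln(F^2/EF^2)]$, provided this quantity stays bounded after multiplication by $\ln(e/\nu[n,\infty))$.

By (1), the weights $\nu(j)(1+j)^2$ meet the first condition, and $\nu(j)(1+j)^2\ln(2+j)$ meet the second. Variance and entropy tensorise [20]. So for independent sites $\zeta=(\zeta_y)$,
$$\mathrm{Var}\,F\lesssim E\sum_y(1+\zeta_y)^2\,(F(\zeta+e_y)-F(\zeta))^2,\tag{16}$$
$$\mathrm{Ent}\,F^2\lesssim E\sum_y(1+\zeta_y)^2\ln(2+\zeta_y)\,(F(\zeta+e_y)-F(\zeta))^2.\tag{17}$$

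Fix $x$ and describe $\eta$ by $\zeta=(\eta_y)_{y\ne x}$. Then $\zeta$ and $\zeta+e_y$ correspond to configurations $\eta=\xi+e_x$ and $\eta'=\xi+e_y$. Define
$$\chi_x(\eta)=\Big(1-\frac8\Delta\max\Big\{0,\ \frac{7\Delta}8-\eta_x,\ \max_{y\ne x}\eta_y-\frac\Delta8\Big\}\Big)_+ .$$
Let $F=\chi_x\,(g-\mu_x)$, extended by zero, with $\mu_x$ chosen so that $EF=0$.

The increment $F(\zeta+e_y)-F(\zeta)$ vanishes unless $\chi_x(\eta)>0$. In that case its modulus is at most
$$|\nabla g|(\xi)+\frac8\Delta\,|g(\eta')-\mu_x|\,\mathbf 1_{V_x\setminus U_x}(\eta').$$
Moreover $P(\eta)\asymp P(\eta')\asymp Z^{-1}\Delta^{-b}\prod_y\nu(\zeta_y)$ there. Using (10) and $\sum_y\eta_y'^2\le N^2$ in (16), we obtain
$$\langle(g-\mu_x)^2;U_x\rangle\le C_1\Big(L^2D_x(g)+\langle(g-\mu_x)^2;V_x\setminus U_x\rangle\Big),$$
with $C_1$ independent of $M_0$.

Now apply (11) to $g-\mu_x$, with $\beta=0$ and $\vartheta=1/(2C_1+2)$. The result is $\langle(g-\mu_x)^2;V_x\rangle\lesssim L^2D_x(g)$. Summing over $x$ and using (10) and (15) proves (5).

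The case $\beta=1$ of (11) and (15), with $\mu_x=0$, similarly gives
$$L^2\langle g^2/M^2\rangle\lesssim\langle g^2\rangle+\tau D(g).\tag{18}$$

### 3.4 Arbitrary initial conditions

Part (ii) rests on a logarithmic Sobolev inequality. If $\langle g^2\rangle=1$, then
$$\langle g^2\ln g^2\rangle\lesssim(1+\tau D(g))\ln L.\tag{19}$$

To prove it, put $\theta_x=\eta_x^4/\sum_y\eta_y^4$ and $F_x(\zeta)=g(\eta)\,(\theta_x\nu(\eta_x)/Z)^{1/2}$, extended by zero. Then $\sum_xEF_x^2=1$. Wherever $F_x\neq0$, the ratio $g^2/F_x^2$ is at most a fixed power of $L$, because $Z\le1$. Therefore
$$\langle g^2\ln g^2\rangle=\sum_xE[F_x^2\ln g^2]\le\sum_x\mathrm{Ent}\,F_x^2+O(\ln L).$$

When a particle leaves $x$, the factor $(\theta_x\nu(\eta_x))^{1/2}$ changes by a relative amount $O(1/\eta_x)$. Hence (17) and (10) give
$$\sum_x\mathrm{Ent}\,F_x^2\lesssim\ln L\,\Big\langle LM\sum_{x:\eta_x>0}\theta_x\Big(|\nabla g|^2(\eta-e_x)+\frac{g^2}{\eta_x^2}\Big)\Big\rangle .$$
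Since $\sum_y\xi_y^4\ge N-1$, we have $\sum_x\theta_x(\xi+e_x)\lesssim1$, so the first term in the average is $\lesssim\tau D(g)$. Since $\sum_x\theta_x/\eta_x^2\le N/M^3$, the second is bounded by (18). This proves (19).

Let $\varrho_t$ be the density with respect to $P$ of the law at time $t$, and let $S(t)=\langle\varrho_t\ln\varrho_t\rangle$. By (1), $S(0)\le\max_\eta\ln(1/P(\eta))\lesssim L$. The inequality $\ln z\le2(\sqrt z-1)$ gives
$$S'(t)=\langle\varrho_t\,\mathcal L\ln\varrho_t\rangle\le-2D(\sqrt{\varrho_t}).$$
Together with (19), this shows that $S(t_1)\lesssim\ln L$ for some $t_1\asymp\tau\ln^2L$. Since $S\ge0$, there is then a time $t\in[t_1,2t_1]$ at which $\tau D(\sqrt{\varrho_t})\lesssim1/\ln L$.

By (5) and the Cauchy–Schwarz inequality, at that time
$$\Big\langle\Big|\varrho_t-\sum_x\mu_x^2\pi_x\Big|\Big\rangle\lesssim(\ln L)^{-1/2}.$$
So the law is within $O((\ln L)^{-1/2})$, in total variation, of a mixture of the $P_x$. The $P_x$ are translates of one another, and their average is $P$. Any mixture of them therefore gives a translation-invariant event its steady state probability. This proves part (ii).

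## 4. Motion of the condensate

We now assume the hypotheses of Theorem B. Fix $k$ and write $\phi_x=e^{ik\cdot x}$. We shall construct a function $\Phi$ with $|\Phi|\le1$ which equals $\psi_k$ with probability $1-O(L^{-a})$ and satisfies
$$\langle g\,\mathcal L\Phi\rangle=-\omega_k\langle g\,\psi_k\rangle+O\big(L^{-a}(q+D(g))\big)\qquad\text{for all }|g|\le1.\tag{20}$$
Sections 4.1–4.4 prove (20), uniformly in $k$. Section 4.5 deduces the theorem.

### 4.1 Regular configurations

Choose $0<\sigma<\min(b-2,3/2)$, with $\sigma>1$ on the driven ring, and put $\varepsilon=L^{-\sigma/(b+1)}$. If $b>3$ let $r=2$. Otherwise let $r$ be slightly less than $b-1$. Finally let $\delta=\varepsilon L^{-a_0}$ with $a_0>0$ small. These choices ensure that
$$\Omega\,\varepsilon^{b+1},\qquad L^{2-b}\varepsilon^{-(b+1)},\qquad L(\delta L)^{-r}\qquad\text{are all }O(L^{-a}).\tag{21}$$
For the third quantity we used $2\sigma<b+1$ and $(b-1)(1-\sigma/(b+1))>1$.

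The von Bahr–Esseen inequality [21] states that $E|\sum Y_w|^r\le2\sum E|Y_w|^r$ for independent centred variables and $1\le r\le2$. So, for independent sites and any weights $0\le h\le1$,
$$\mathrm{Prob}\Big(\Big|\sum_wh(w)(\zeta_w-\rho_c)\Big|>\delta\Delta\Big)=O(L^{-a}).\tag{22}$$

For large constants $K$ and $J$, put $\varepsilon_j=3^{2-j}\varepsilon$ and $\ell=\varepsilon_K\Delta/(5J)$. The *clusters* of $\eta$ are the sites in $B(\eta)=\{x:\eta_x>\ell\}$. We call $\eta$ *regular* if $|B(\eta)|<K$ and
$$\Big|\sum_{w\notin B}h_z^B(w)\,(\eta_w\mathbf 1_{\eta_w\le\ell}-\rho_c)\Big|\le2J\ell\qquad\text{whenever }z\in B,\ |B|\le K.\tag{23}$$

Irregular configurations are rare for independent sites. The probability of $K$ or more clusters is $O((L\ell^{-r})^K)$. Each sum in (23) has mean $O(L\ell^{1-r})=o(\ell)$ and variance $V=O(L\ell^{2-r})$. By Bennett's inequality [20], it deviates from its mean by $J\ell$ with probability at most $2(eV/J\ell^2)^J$. There are $O(L^K)$ such sums, and $L\ell^{-r}=O(L^{-a})$ with $a$ independent of $K$ and $J$. Choosing first $K$ and then $J$, we make the probability of irregularity $O(L^{-2b-3})$.

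We assign the excess mass to the sites of $B$ according to where the walk would deliver it:
$$m_z^B(\eta)=\frac1\Delta\sum_wh_z^B(w)(\eta_w-\rho_c),\qquad\sum_{z\in B}m_z^B=1.$$
If $\eta$ is regular, $B\supseteq B(\eta)$ and $|B|\le K$, then (23) gives
$$|\Delta m_z^B-\eta_z|\le3J\ell\le\varepsilon\Delta.\tag{24}$$
In particular, every regular configuration has $M\gtrsim L$.

We can now evaluate $Z$. By (1) and (22), the configurations with a single cluster and $|M-\Delta|\le\varepsilon\Delta$ contribute $LA\Delta^{-b}(1+O(L^{-a}))$. They include all regular configurations with one cluster. Regular configurations with more clusters contribute $O(L\cdot L^{-b}\cdot L\ell^{1-b})$. Hence
$$Z=LA\Delta^{-b}\,(1+O(L^{-a})).\tag{25}$$

The same count has three further consequences. There is a single cluster with probability $1-O(L^{-a})$. Irregular configurations have probability $O(L^{-b-4})$. Under $P_x$, the sites other than $x$ are within $O(L^{-a})$, in total variation, of independent sites with law $\nu$. The last statement is a quantitative form of the theorem of [5].

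### 4.2 The test function

Let $\chi$ now be a smooth function, symmetric about $1/2$, with $\chi^{(i)}=O(\varepsilon^{-i})$. We take it to vanish for $t\le\varepsilon$, to increase on $[\varepsilon,2\varepsilon]$, and to equal 1 on $[2\varepsilon,1-2\varepsilon]$. Define $G$ by
$$G'(t)=I^{-1}\chi(t)\,t^b(1-t)^b,\qquad G(0)=0,\quad G(1)=1,$$
with $G$ constant outside $[0,1]$. Then $I=I_b+O(\varepsilon^{b+1})$, and $|G^{(i)}(t)|\lesssim|t|^{b+1-i}$ for $i\le3$. Also
$$G''+b\Big(\frac1{1-t}-\frac1t\Big)G'=I^{-1}\chi'(t)\,t^b(1-t)^b.\tag{26}$$

We define $\Phi_B$ recursively. For one and two sites,
$$\Phi_{\{x\}}=\phi_x,\qquad\Phi_{\{x,y\}}=\phi_xG(m_x^{\{x,y\}})+\phi_yG(m_y^{\{x,y\}}).$$
For $3\le|B|=j\le K$ we smoothly discard one of the lightest sites:
$$\Phi_B=\sum_{z\in B}p_z\,\Phi_{B\setminus z},\qquad p_z\propto\prod_{z'\in B}\chi_0\Big(\frac{m_z^B-m_{z'}^B}{\varepsilon_j}\Big),\qquad\sum_zp_z=1 .$$
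Here $\chi_0\ge0$ is a fixed smooth function, equal to 1 on $(-\infty,0]$ and to 0 on $[1,\infty)$. The normalising sum is at least 1, so the $i$th derivatives of $p_z$ are $O(\varepsilon^{-i})$. The Markov property of the walk gives
$$m_x^{B\setminus z}=m_x^B+h_x^{B\setminus z}(z)\,m_z^B,\tag{27}$$
so $\Phi_B$ is a smooth function of $m^B$.

The purpose of this construction is that a light site has no effect at all:
$$m_z^B\le\varepsilon_{|B|}\quad\Longrightarrow\quad\Phi_B=\Phi_{B\setminus z}.\tag{28}$$
This is clear for $|B|=2$. Let $|B|=j\ge3$, and suppose $p_{z'}>0$ for some $z'\ne z$. Then $m^B_{z'}\le2\varepsilon_j$. By (27), both $m_z^{B\setminus z'}$ and $m_{z'}^{B\setminus z}$ are at most $3\varepsilon_j=\varepsilon_{j-1}$. By induction $\Phi_{B\setminus z'}=\Phi_{B\setminus\{z,z'\}}=\Phi_{B\setminus z}$, which proves (28).

We set $\Phi(\eta)=\Phi_{B(\eta)}(\eta)$ if $1\le|B(\eta)|\le K$, and $\Phi=0$ otherwise. Then $|\Phi|\le1$, and $\Phi=\psi_k$ whenever there is one cluster.

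Suppose $\eta$ is regular and one hop leads to $\eta'$. Put $B'=B(\eta)\cup B(\eta')$. Each of $B(\eta)$ and $B(\eta')$ omits at most one site $z$ of $B'$, and such a site has $\eta_z\le\ell+1$. By (24), $\Delta m_z^{B'}(\eta')\le\ell+2+3J\ell\le\varepsilon_K\Delta$. So (28) gives $\Phi(\eta')=\Phi_{B'}(\eta')=\Phi_{B(\eta)}(\eta')$.

Thus, at a regular configuration, *we may compute $\mathcal L\Phi$ with the set of clusters held fixed*. In particular $\mathcal L\Phi=0$ when there is one cluster. Irregular configurations contribute $O(L^{-b-3})=O(qL^{-a})$ to (20), since $|\mathcal L\Phi|\lesssim L$ everywhere.

For fixed $B$, the properties of $h_z^B$ listed in section 2.2 give
$$\mathcal Lm_z^B=\frac1\Delta\sum_{w\in B}(u(\eta_w)-1)\,\big((W-1)h_z^B\big)(w).\tag{29}$$
The fluid sites do not appear in this drift, even when the hopping is driven.

### 4.3 Three or more clusters

Let $\eta$ be regular, with $B=B(\eta)$ and $|B|=j\ge3$. Let $x$ be a largest cluster and $t\Delta$ the size of the second largest, so that $t\gtrsim\varepsilon$.

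Within a distance $O(1/\Delta)$ of $m^B(\eta)$, the $i$th derivatives of $\Phi_B$ are $O(t^{b+1}\varepsilon^{-i})$ for $i=1,2$. This is immediate if $t$ exceeds a small constant. Otherwise (24) and (27) show that all masses other than that of $x$ stay $O(t)$ throughout the recursion, so $x$ is never discarded. Then $\Phi_B-\phi_x$ is a sum of products of the $p_z$ with one factor $(\phi_y-\phi_x)G(m_y^{\{x,y\}})$, and the bound follows from those on $G$.

By (3) and (29), $|\mathcal Lm_z^B|\lesssim c_B/(\Delta\ell)$. The squared increments of $m_z^B$, weighted by the hop rates, sum to $O(c_B/\Delta^2)$. Taylor's theorem therefore gives
$$|\mathcal L\Phi|\lesssim\frac{c_B\,t^{b+1}}{(\varepsilon\Delta)^2}.$$

We now average this bound. The occupation of $x$ is fixed by the other sites, and $\nu(\eta_x)/Z\lesssim1/L$. The second cluster contributes $\sum_{n\le N}\nu(n)(n/\Delta)^{b+1}\lesssim L^{1-b}$. Each further cluster contributes $O(\ell^{1-b})$. Finally $\sum_{|B|=j}c_B\lesssim\mathcal CL^{j-1}$. The total contribution to $\langle|\mathcal L\Phi|\rangle$ is thus at most a constant times
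$$q\,\varepsilon^{-2}\sum_{j=3}^{K}(L\ell^{1-b})^{j-2}\lesssim q\,L^{2-b}\varepsilon^{-(b+1)}=O(qL^{-a}).$$

### 4.4 Two clusters

Let $B(\eta)=\{x,y\}$ with $\eta_y=j\le\eta_x$, and let $\zeta$ denote the other sites. We write $t=j/\Delta$, $h=h_y^{\{x,y\}}$, $m=m_y^{\{x,y\}}$ and $c=c(y-x)$. The numbers
$$\mathcal E_w=\tfrac12\sum_{w'}W(w'-w)(h(w')-h(w))^2$$
sum to $c$. For regular $\eta$ we have $\mathcal L\Phi=(\phi_y-\phi_x)\mathcal LG(m)$, and by (29)
$$\mathcal LG(m)=\frac{c\,G'(m)}\Delta\,(u(\eta_x)-u(j))+\frac{G''(m)}{\Delta^2}\sum_w\mathcal E_wu(\eta_w)+O\Big(\frac{c\,t^{b-2}}{\Delta^3}\Big).\tag{30}$$
Since $|m|\lesssim t$, this is $O(c\,t^{b-1}/\Delta^2)$. The total weight of this bound is of order
$$\frac1L\sum_{x\ne y}c(y-x)\sum_{\ell<j\le N}\nu(j)\frac{t^{b-1}}{\Delta^2}\lesssim q\ln L.\tag{31}$$

Call $\zeta$ *typical*, and write $\zeta\in\mathcal T$, if $\max_w\zeta_w\le\ell$ and both $\sum_w(\zeta_w-\rho_c)$ and $\sum_wh(w)(\zeta_w-\rho_c)$ are at most $\delta\Delta$ in modulus. By (22), independent sites are typical with probability $1-O(L^{-a})$. So by (31), atypical $\zeta$ contribute $O(qL^{-a})$.

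For typical $\zeta$ we have $t\le\frac12+\delta$, and the range $t>\frac12-\delta$ contributes $O(q\delta)$. We may therefore sum over $\zeta\in\mathcal T$ and $\ell<j\le(\frac12-\delta)\Delta$. The requirement of regularity can be dropped from this sum at a cost $O(L^{-b-3})$.

In this range $m=t+O(\delta)$, $\eta_x/\Delta=1-t+O(\delta)$ and $\delta/t=O(L^{-a})$. By (25),
$$P(\eta)=\frac{A\,(1+O(L^{-a}))}{L\Delta^b\,t^b(1-t)^b}\prod_w\nu(\zeta_w).\tag{32}$$
We insert the expansion of $u$ into (30) and use (26). All errors are $O(L^{-a})$ times the sum (31). Combining this with sections 4.2 and 4.3, we find
$$\langle g\mathcal L\Phi\rangle=\frac A{L\Delta^{b+2}}\sum_{x\ne y}(\phi_y-\phi_x)\sum_jE\Big[g\,\Big\{\frac{c\,\chi'(t)}I+\frac{G''(t)}{t^b(1-t)^b}\sum_{w\ne x,y}\mathcal E_w(u(\zeta_w)-1)\Big\};\mathcal T\Big]+O(qL^{-a}).\tag{33}$$

**a) The fluctuating term.** By (1), $E[F(\zeta)(u(\zeta_w)-1)]=E[F(\zeta+e_w)-F(\zeta)]$. We apply this with $F=g\mathbf 1_{\mathcal T}$. The probability that $\zeta$ or $\zeta+e_w$ is atypical is $O(L^{-a})$, so these cases contribute $O(qL^{-a})$ by (31).

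In the remaining cases the difference is at most $|\nabla g|(\xi)$, with $\xi=\eta-e_x$. Each $\xi$ arises from at most one choice of $(x,y,j,\zeta)$. By the Cauchy–Schwarz inequality and (10), their contribution is at most a constant times
$$\frac1{\Delta^2}\sum_\xi P'(\xi)\,c\,t^{b-1}|\nabla g|(\xi)\lesssim\frac{(\mathcal CL^{1-b})^{1/2}(RD(g))^{1/2}}{\Delta^2}\asymp\frac{\sqrt R}L\,\sqrt{qD(g)}.$$
Since $R\lesssim L$, this lies within the error allowed in (20).

**b) The main term.** Let $\bar g_{xy}(j)=E[g;\mathcal T]$, evaluated with $\eta_y=j$. The weights $\chi'(j/\Delta)/\Delta$ in (33) are non-negative, are supported on $\varepsilon\Delta\le j\le2\varepsilon\Delta$, and sum to $1+O(L^{-a})$. The main term thus involves an average of $\bar g_{xy}(j)$ over that range.

By the last paragraph of section 4.1, $\bar g_x:=L\langle\pi_xg\rangle$ is within $O(L^{-a})$ of an average of $\bar g_{xy}(j)$ over $j\le\ell$. Replacing the first average by $\bar g_x$, and using $c(y)=c(-y)$, turns the main term into
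$$\frac\kappa L\sum_{x\ne y}c(y-x)(\phi_y-\phi_x)\,\bar g_x=-\omega_k\langle g\psi_k\rangle .$$
Apart from $O(qL^{-a})$, the error made is at most a constant times
$$\frac\kappa L\sum_{x\ne y}c(y-x)\sum_{j<2\varepsilon\Delta}|\bar g_{xy}(j+1)-\bar g_{xy}(j)|.\tag{34}$$

Each difference in (34) is an average of $g_\xi(y)-g_\xi(x)$ with $\xi_y=j$, and $|g_\xi(y)-g_\xi(x)|^2\le R(y-x)\mathcal E(g_\xi)$. Also $L^{-1}\prod_w\nu(\zeta_w)\asymp P'(\xi)/\nu(j)$. So (34) is at most a constant times
$$\kappa\sum_x\sum_\xi P'(\xi)\,\mathcal E(g_\xi)^{1/2}Q_x(\xi),\qquad Q_x(\xi)=\sum_{y\ne x}c(y-x)\sqrt{R(y-x)}\;\frac{\mathbf 1_{\xi_y<2\varepsilon\Delta}}{\nu(\xi_y)} .$$
Here $\xi$ runs over configurations with $\xi_x\ge\Delta/2$ and all other occupations at most $2\varepsilon\Delta$, so $\xi$ determines $x$.

On these configurations $P'(\xi)\lesssim L^{-1}\prod_{y\ne x}\nu(\xi_y)$. The terms of $Q_x$ are independent under $E$, whence
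$$\sum_x\sum_\xi P'Q_x^2\lesssim EQ_0^2\lesssim\Omega\,\mathcal C\,(\varepsilon\Delta)^{b+1}+R\,(\mathcal C\varepsilon\Delta)^2 .$$
By (2) and the Cauchy–Schwarz inequality, (34) is therefore
$$\lesssim\sqrt{qD(g)}\;\big(\Omega\,\varepsilon^{b+1}+q\tau\big)^{1/2}.$$
The last factor is $O(L^{-a})$ by (9) and (21). This establishes (20).

### 4.5 The slow eigenvalues

The generator preserves the space $\mathcal H_k$ of functions which transform under translations as $\psi_k$ does. These spaces are mutually orthogonal. Put $\hat\psi=\psi_k/\|\psi_k\|$, noting that $\|\psi_k\|=1-O(L^{-a})$. For $v\in\mathcal H_k$, let $v_\perp$ be the component orthogonal to $\hat\psi$. The $\pi_x$ span the same space as the $\psi_k$, so (5) and Jensen's inequality give
$$D(v)\ge\gamma\|v_\perp\|^2,\qquad\gamma=1/(C\tau).\tag{35}$$

For $\mathrm{Re}\,s>-\gamma$, (35) shows that the compression of $s-\mathcal L$ to the complement of $\hat\psi$ in $\mathcal H_k$ is invertible. Hence there are a unique $v(s)=\hat\psi+v_\perp(s)$ and a number $\Xi(s)$, both analytic in $s$, such that
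$$(s-\mathcal L)v(s)=(s+\Xi(s))\,\hat\psi.\tag{36}$$
Taking the inner product with $v(s)$ gives
$$\mathrm{Re}\,\Xi(s)=D(v)+\mathrm{Re}\,s\,\|v_\perp\|^2\ge0.\tag{37}$$

We first evaluate $\Xi(q)$. The function $g=q(q-\mathcal L^\dagger)^{-1}\psi_k^*$ satisfies $|g|\le1$, because $\mathcal L^\dagger$ is a Markov generator. It also satisfies $\mathcal L^\dagger g=q(g-\psi_k^*)$, which gives $D(g)\le q$ and
$$\langle g\mathcal L\Phi\rangle=q(\langle g\psi_k\rangle-1)+O(qL^{-a}).$$
Comparison with (20) yields $(q+\omega_k)\langle g\psi_k\rangle=q(1+O(L^{-a}))$. On the other hand, (36) gives $\langle g\psi_k\rangle=q\|\psi_k\|^2/(q+\Xi(q))$. Thus
$$\Xi(q)=\omega_k+O(qL^{-a}).$$

By (37), $\Xi$ has non-negative real part on the disc $|s-q|<\gamma$. The Borel–Carathéodory inequality then gives
$$|\Xi(s)-\Xi(q)|\le\frac{2|s-q|}{\gamma-|s-q|}\,\mathrm{Re}\,\Xi(q).$$
Since $q/\gamma=O(L^{-a})$, it follows that $\Xi(s)=\omega_k+O(qL^{-a})$ throughout $|s|\le3q$.

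By Rouché's theorem, $s+\Xi(s)$ has a zero $s=-\lambda_k$ with $\lambda_k=\omega_k+O(qL^{-a})$. By (36), $v_k=v(-\lambda_k)$ is an eigenfunction. It satisfies $D(v_k)=\mathrm{Re}\,\lambda_k\|v_k\|^2$, so (35) gives $\|(v_k)_\perp\|^2\lesssim q/\gamma$. Together with (9), this proves (7) for $k\ne0$. For $k=0$ we simply have $v_0=1$ and $\lambda_0=0$.

Let $\lambda$ be any other eigenvalue in $\mathcal H_k$, counted with algebraic multiplicity. Schur triangularisation provides orthonormal $v,v'\in\mathcal H_k$ with
$$\mathrm{Re}(\lambda_k+\lambda)=D(v)+D(v')\ge\gamma(\|v_\perp\|^2+\|v'_\perp\|^2)\ge\gamma .$$
Hence $\mathrm{Re}\,\lambda\ge\gamma/2$.

Finally, $e^{t\mathcal L}$ is a contraction, so (7) implies $\|e^{t\mathcal L}\psi_k-e^{-\omega_kt}\psi_k\|=O(L^{-a})$ uniformly in $t\ge0$. Ties for the maximum have probability $O(L^{-a})$, so each $e^{ik\cdot X}$ in (8) may be replaced by $\psi_k$. Conditioning on the trajectory up to $t_{n-1}$ then replaces the last factor by $e^{-\omega_{k_n}(t_n-t_{n-1})}$, with error $O(L^{-a})$. Induction on $n$ gives (8) and completes the proof of Theorem B.

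### 4.6 Sharpness of the coarsening time scale

It remains to prove Theorem A(iii). Let $W$ be symmetric. By Theorem B, it suffices to find a non-zero eigenvalue $\lesssim1/\tau$ in $\mathcal H_0$.

Take $k$ to be a smallest non-zero wave vector. Then $\omega_k\lesssim L^{-b}/R$. On the ring this follows from section 2.4, and on the other lattices from $\mathcal C\lesssim L/R$. Putting $g=\Phi^*$ in (20) and using (9) gives $D(\Phi)\lesssim\omega_k$.

The function $F=1-|\Phi|$ is translation invariant, and $D(F)\le D(\Phi)$. It vanishes with probability tending to one, so its variance is at least $\langle F^2\rangle/2$.

Consider the configurations of section 4.4 with $\zeta$ typical and $\frac14\le t\le\frac13$. On these,
$$F\ge\tfrac12(1-|\Phi|^2)=\tfrac12G(m)(1-G(m))\,|\phi_x-\phi_y|^2\gtrsim|\phi_x-\phi_y|^2 .$$
By (32) they have probability $\asymp L^{-b}$ for each pair $(x,y)$. The average of $|\phi_x-\phi_y|^4$ over pairs is at least 4, so $\langle F^2\rangle\gtrsim L^{2-b}$. The variational principle now gives a non-zero eigenvalue in $\mathcal H_0$ which is
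$$\lesssim\frac{L^{-b}/R}{L^{2-b}}=\frac1\tau ,$$
as required.

## 5. Summary and open questions

We have shown that the condensed ZRP forgets everything about its initial state, apart from the position of the condensate, within a time of order $\tau\ln^2L$. For symmetric hopping, the coarsening time scales presented heuristically in [2] are the exact orders of the corresponding relaxation time. On a longer scale the condensate moves as a random walker with rates $\kappa c(y)$, and this motion accounts for all $L$ slow eigenvalues.

Three questions remain.

- The inequality (5) sees only the symmetric part of the dynamics. For driven hopping the expected coarsening time is $L^2$ in every dimension. Our bound has this order, up to logarithms, for $d\ge2$, but gives $L^3$ on the driven ring. This insensitivity to the drive is why Theorem B leaves the driven ring with $2<b\le3$ open.
- We have not derived the growth law of the mean cluster size during coarsening, or its scaling function.
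- Our estimates use the power-law tail of $\nu$. Rates $u(n)\simeq1+b/n^\lambda$ with $0<\lambda<1$ will need different ones.

## References

[1] Spitzer F 1970 *Adv. Math.* **5** 246

[2] Evans M R and Hanney T 2005 *J. Phys. A* **38** R195

[3] Jeon I, March P and Pittel B 2000 *Ann. Probab.* **28** 1162

[4] Grosskinsky S, Schütz G M and Spohn H 2003 *J. Stat. Phys.* **113** 389

[5] Armendáriz I and Loulakis M 2009 *Probab. Theory Relat. Fields* **145** 175

[6] Godrèche C 2003 *J. Phys. A* **36** 6313

[7] Godrèche C and Luck J M 2005 *J. Phys. A* **38** 7215

[8] Beltrán J and Landim C 2012 *Probab. Theory Relat. Fields* **152** 781

[9] Landim C 2014 *Commun. Math. Phys.* **330** 1

[10] Seo I 2019 *Commun. Math. Phys.* **366** 781

[11] Beltrán J, Jara M and Landim C 2017 *Probab. Theory Relat. Fields* **169** 1169

[12] Beltrán J, Choi K and Landim C 2026 Dimension-decaying diffusion processes as the scaling limit of condensing zero-range processes, arXiv:2601.02935

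[13] Kim S and Lee S 2026 Condensation and metastability in the supercritical two-species zero-range process via resolvent and $H^1$-approximation, arXiv:2609.03821

[14] Bovier A and Neukirch R 2014 A note on metastable behaviour in the zero-range process, in *Singular Phenomena and Scaling in Mathematical Models* (Springer)

[15] Armendáriz I, Grosskinsky S and Loulakis M 2017 *Probab. Theory Relat. Fields* **169** 105; arXiv:1507.03797

[16] Bakry D, Barthe F, Cattiaux P and Guillin A 2008 *Electron. Commun. Probab.* **13** 60

[17] Landim C, Marcondes D and Seo I, A resolvent approach to metastability, arXiv:2102.00998

[18] Levin D A and Peres Y 2017 *Markov Chains and Mixing Times* 2nd edn (American Mathematical Society) chapters 9 and 10

[19] Miclo L 1999 *Markov Process. Relat. Fields* **5** 319

[20] Boucheron S, Lugosi G and Massart P 2013 *Concentration Inequalities* (Oxford University Press)

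[21] von Bahr B and Esseen C-G 1965 *Ann. Math. Statist.* **36** 299
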